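\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{ithm}{Theorem}
\newtheorem{icor}[ithm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{cthm}[thm]{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{idefi}{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Fbar}{\overline{\F}}
\newcommand{\Vbar}{\overline{V}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fP}{\mathfrak{P}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Tr}{Tr}
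\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\cyc}{cyc}

\title{Determinants of Subquotients of Galois Representations\\ Associated to Smooth Projective Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a smooth projective variety over a number field $K$. We show that once $\ell$ exceeds a fixed polynomial in the discriminant of $K$, the determinant of each subquotient of the mod-$\ell$ reduction of $H^r(X_{\bar K},\Q_\ell)$ has a bounded power that is the reduction of an explicit algebraic Hecke character. No hypothesis is made on the reduction of $X$ at any prime. The constants depend only on $[K:\Q]$ and on the dimension and degree of $X$; for surfaces and Calabi--Yau threefolds, the Betti numbers can replace the degree. This extends the theorem of Larson and Vaintrob on abelian varieties to all cohomological degrees, as they proposed, and replaces their exponential bound by a polynomial one.

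Using the recently established zero-free half-plane for Hecke $L$-functions, we then show that the determinant itself lifts to a Hecke character with the expected Hodge type when $\ell$ also exceeds a power of the logarithm of the conductor. We also prove the analogue of the Rasmussen--Tamagawa conjecture for these varieties.
\end{abstract}

\section{Introduction}

Let $X$ be a smooth, projective, geometrically connected variety over a number field $K$, and let $r\ge 0$. For each prime $\ell$, the group $G_K=\Gal(\bar K/K)$ acts on
\[V_\ell=H^r(X_{\bar K},\Q_\ell)^\vee .\]
Reducing a stable lattice modulo $\ell$, extending scalars to $\Fbar_\ell$ and semisimplifying gives a representation $\Vbar_\ell$ that does not depend on the lattice. Following Larson and Vaintrob \cite{LV}, we call the determinant of a $d$-dimensional subquotient of $\Vbar_\ell$ an \emph{associated character of degree $d$}. If $X$ is an elliptic curve and $r=d=1$, these include the characters of the $K$-rational $\ell$-isogenies.

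The determinant of a subquotient of $V_\ell\otimes\Qbar_\ell$ is a Hodge--Tate character, so it comes from an algebraic Hecke character \cite{SerreAb}. We ask how much of this survives modulo $\ell$, with a bound on $\ell$ that does not change as $X$ varies.

The question begins with Serre's open image theorem \cite{Serre72}, whose proof treats the associated characters of one elliptic curve at a time. Mazur \cite{Mazur} treated all elliptic curves over $\Q$ at once, and Momose \cite{Momose} classified the isogeny characters of large degree over a given number field. Larson and Vaintrob \cite{LV} extended the classification to abelian varieties of any fixed dimension and to every $d$. They suggested that it should hold in higher cohomology as well. They noted that their method applies to varieties with good reduction everywhere, and that the obstacle in general is the absence of a semistable reduction theorem. The later results on higher cohomology known to us avoid this obstacle, either by fixing $X$, as in Hui's work \cite{Hui}, or by assuming semistability at $\ell$, as in the work of Ozeki and Ozeki--Taguchi \cite{Ozeki,OT}.

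We remove the obstacle for the following varieties.

\begin{idefi}
A smooth, projective, geometrically connected variety $X$ over a field of characteristic zero has \emph{complexity at most $b$} if one of the following holds.
\begin{enumerate}
\item[(i)] $X$ has dimension at most $b$, and has a projective embedding of degree at most $b$.
\item[(ii)] The sum of the Betti numbers of $X$ is at most $b$, and $X$ is an abelian variety, a curve, a surface, or a threefold with $H^2(X,\OO_X)=0$.
\end{enumerate}
\end{idefi}

The fibres of any one smooth projective family with geometrically connected fibres have bounded complexity. So do all K3 surfaces taken together, and all Calabi--Yau threefolds with given Betti numbers.

From now on, $X$ has complexity at most $b$ and $[K:\Q]\le n$. We write $\Delta_K$ for the absolute discriminant of $K$ and $b_r$ for the $r$th Betti number of $X$. The result is easiest to state when $K$ has no CM subfield, for instance when $K$ has a real place.

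\begin{ithm}[Corollary~\ref{nocm}]
There are positive integers $C$ and $w$, depending only on $b$ and $n$, with the following property. If $K$ has no CM subfield and $\ell>C\Delta_K^C$, then every associated character $\psi$ of degree $d$ satisfies
\[\psi^{2w}=\cyc_\ell^{aw}\]
for an integer $0\le a\le 2dr$, where $\cyc_\ell$ is the mod-$\ell$ cyclotomic character.
\end{ithm}

For general $K$, other Hecke characters appear. In Section~\ref{sec:alg} we define a \emph{balanced type} to be a rational-valued function $\mu$ on the embeddings of $K$ whose values at complex conjugate embeddings have a constant integer sum. It determines a field $F_\mu$, which is $\Q$ or a CM field, a positive integer $e(\mu)$, and a Hecke character $\chi_\mu$ of infinity type $e(\mu)\mu$, with values in $F_\mu^\times$ modulo roots of unity.

\begin{ithm}[Theorem~\ref{main}]\label{imain}
There are positive integers $C$ and $w$, depending only on $b$ and $n$, with the following property. If $\ell>C\Delta_K^C$ and $\psi$ is an associated character of degree $d$, then there is a balanced type $\mu$ with values in $[0,dr]$ such that
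\[\psi^{e(\mu)w}\equiv\chi_\mu^{w}\qquad\text{and}\qquad e(\mu)\cdot[F_\mu:\Q]\le\binom{b_r}{d}.\]
\end{ithm}

For given $K$ and $b$, only finitely many characters $\chi_\mu^w$ occur. The inequality is the one in \cite{LV}, with $b_r$ in place of $2g$. The dependence on $K$ improves on \cite{LV} already for abelian varieties. There, the exceptional primes divide an integer whose logarithm is bounded in terms of the regulator and the class number, so the resulting bound on $\ell$ is exponential in a power of $\Delta_K$.

The exponent $e(\mu)$ allows $\psi$ to be a root of a Hecke character, such as a square root of $\cyc_\ell$. No such root occurs $\ell$-adically. We can exclude these roots at the price of a weak dependence on the bad reduction of $X$. The remaining results of this introduction use the zero-free half-plane for Hecke $L$-functions (Theorem~\ref{qrh}), which is at present available in preprint form. The two theorems above do not use it. Let $N_X$ be the product of the rational primes other than $\ell$ that lie below a prime of bad reduction of $X$.

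\begin{ithm}[Theorem~\ref{lift}]\label{ilift}
There is a constant $C=C(b,n)$ such that, if $\ell>C(\Delta_K\log 3N_X)^C$, then every associated character of degree $d$ is the reduction of an algebraic Hecke character $\chi$ of weight $dr$. Each exponent in the infinity type of $\chi$ is a sum of $d$ of the $b_r$ Hodge weights of $H^r(X)$. For almost all $v$, the value $\chi(v)$ is a root of unity times a product of $d$ of the Frobenius eigenvalues at $v$.
\end{ithm}

\begin{icor}[Corollary~\ref{cmcor}]
In the same range of $\ell$, the following hold.
\begin{enumerate}
\item If $r$ is odd and $K$ has no CM subfield, then every irreducible constituent of $\Vbar_\ell$ has even dimension.
\item If $\Vbar_\ell$ is a sum of characters, then for every prime $\ell'$ the semisimplification of $V_{\ell'}$ is potentially abelian.
\end{enumerate}
\end{icor}

Say that $X$ is \emph{heavenly at $\ell$ in degree $r$} if it has good reduction away from $\ell$ and $\Vbar_\ell$ is a sum of powers of $\cyc_\ell$. The second condition says that $G_{K(\zeta_\ell)}$ acts on $V_\ell$ through a pro-$\ell$ group. Rasmussen and Tamagawa \cite{RT1} conjectured that for large $\ell$ no abelian variety of a given positive dimension over $K$ is heavenly in degree $1$, and they proved this under GRH \cite{RT2}. Classes of algebraic cycles can be heavenly at every prime, so in higher degree the statement must take the following form.

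\begin{ithm}[Theorem~\ref{rt}]
There is a constant $C=C(b,n)$ such that, if $X$ is heavenly at $\ell$ in degree $r$ and $\ell>C(\log 3\Delta_K)^C$, then $h^{i,r-i}(X)=0$ for all $i\neq r/2$. In particular, for such $\ell$ no K3 surface over $K$ is heavenly in degree $2$.
\end{ithm}

These results fall short of the full uniformity problem in two ways. First, they classify determinants, and do not prove that $\Vbar_\ell$ is irreducible for $\ell$ beyond a bound independent of $X$. For elliptic curves, such a bound has recently been announced by Alp\"oge, and deduced from the Bombieri--Lang conjecture by \c{T}urca\c{s}; see \cite{Turcas}. Second, for arbitrary varieties we cannot replace the degree by the Betti numbers. Our proof would give this if the Weil--Deligne representation on each $H^r$ were known to have rational traces, as conjectured by Serre--Tate and Fontaine.

The proof follows the plan of Serre, Momose and Larson--Vaintrob: we control $\psi$ on inertia groups and on Frobenius elements, and then apply class field theory. Three steps are different. Locally, we do not use semistable models of $X$. Ochiai's theorem gives the rationality of alternating sums of traces, and induction on hyperplane sections turns this into a bound on the monodromy of each cohomology group, including at $\ell$. For the inequality in Theorem~\ref{imain} we need exact rationality, which we obtain at large primes by moving to equal characteristic. Globally, the earlier arguments evaluate $\psi$ on fundamental units and on generators of high powers of ideals, and these can be exponentially large. We use instead elements of polynomial size with a bounded number of prime factors, which a sieve provides.

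Section~\ref{sec:alg} constructs the characters $\chi_\mu$. Section~\ref{sec:local} contains the local results. In Section~\ref{sec:global} we combine them to prove Theorem~\ref{imain}, and derive two corollaries. Section~\ref{sec:small} treats varieties whose conductor is small compared with $\ell$.

\medskip

\emph{Notation Conventions:} A quantity is \emph{bounded} if it is bounded in terms of $b$ and $n$. The letter $C$ denotes a bounded positive constant, which may change from line to line. We fix an embedding $\Qbar\hookrightarrow\Qbar_\ell$, and all congruences are modulo the corresponding prime $\fl$. The \emph{house} of an algebraic number is the largest absolute value of its conjugates. A \emph{$q$-Weil integer of weight $a$} is an algebraic integer all of whose conjugates have absolute value $q^{a/2}$. Uniformizers correspond to arithmetic Frobenius elements under the Artin map, and the cyclotomic character has Hodge--Tate weight $1$. The \emph{Hodge weights} of $H^r(X)$ are the integers $i$, each taken $h^{i,r-i}(X)$ times.

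\section{Algebraic Characters and Their Roots}\label{sec:alg}

This section recasts the characters $\psi_{F,\Phi}$ of \cite{LV} so as to allow rational exponents.

\subsection{Balanced Types}

Let $\Sigma_K$ be the set of embeddings $K\hookrightarrow\Qbar$. The group $G_\Q$ acts transitively on $\Sigma_K$, and hence acts on functions on $\Sigma_K$.

\begin{defi}
A \emph{type} is a function $\mu\colon\Sigma_K\to\Q$. It is \emph{balanced of weight $a\in\Z$} if $\mu(\sigma)+\mu(\iota\sigma)=a$ for every $\sigma$ and every complex conjugation $\iota\in G_\Q$. We write $F_\mu$ for the fixed field of the stabilizer of $\mu$ in $G_\Q$.
\end{defi}

The field $F_\mu$ lies in the Galois closure of $K$.

\begin{lm}\label{cmfield}
Let $\mu$ be balanced. If $\mu$ is constant then $F_\mu=\Q$. Otherwise $F_\mu$ is a CM field, and $K$ has a CM subfield.
\end{lm}

\begin{proof}
Every complex conjugation acts on the orbit of $\mu$ by $\nu\mapsto a-\nu$. So all complex conjugations induce the same central automorphism of the Galois closure of $F_\mu$. This automorphism is trivial on $F_\mu$ exactly when $\mu=a/2$. This proves the assertions about $F_\mu$.

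The type $\mu$ is fixed by the closed normal subgroup of $G_\Q$ generated by the products of two complex conjugations. The fixed field of this subgroup is the compositum $\Q^{\rm cm}$ of all CM fields. Hence $\mu(\sigma)$ depends only on the restriction of $\sigma$ to $K\cap\Q^{\rm cm}$. If this field is totally real, then $\mu(\iota\sigma)=\mu(\sigma)$, and $\mu$ is constant.
\end{proof}

\subsection{The Character $\chi_\mu$}

Let $\mu$ be balanced of weight $a$, and put $F=F_\mu$. Let $e_0$ be the least common denominator of the values of $\mu$. If $e_0\mid e$, then
\[x\longmapsto x^{e\mu}:=\prod_{\sigma}\sigma(x)^{e\mu(\sigma)}\]
is a morphism between the $\Q$-tori defined by $K^\times$ and $F^\times$. It therefore induces a homomorphism $\fa\mapsto\fa^{e\mu}$ from fractional ideals of $K$ to fractional ideals of $F$. We have $x^{e\mu}\,\overline{x^{e\mu}}=\Nm(x)^{ae}$.

As in \cite{LV}, let $\mathrm{Cl}^W(F)$ be the group of fractional ideals of $F$ modulo the principal ideals $(\beta)$ with $\beta\bar\beta\in\Q$. Then $\fa\mapsto\fa^{e_0\mu}$ induces a homomorphism
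\begin{equation}\label{clw}
\mathrm{Cl}(K)\longrightarrow\mathrm{Cl}^W(F).
\end{equation}

\begin{defi}
Let $e_1$ be the exponent of the image of \eqref{clw}, and put $e(\mu)=e_0e_1$. For a fractional ideal $\fa$ of $K$, let $\chi_\mu(\fa)$ be a generator $\beta$ of $\fa^{e(\mu)\mu}$ with $\beta\bar\beta\in\Q$.
\end{defi}

Necessarily $\beta\bar\beta=(\Nm\fa)^{ae(\mu)}$, so $\beta$ is unique up to a root of unity by Kronecker's theorem. If $w$ kills the roots of unity in $F$, then $\chi_\mu^w$ is an unramified algebraic Hecke character with values in $F$, and
\begin{equation}\label{principal}
\chi_\mu^w((x))=x^{e(\mu)w\mu}\qquad(x\in K^\times).
\end{equation}

We will pass from congruences to equalities by the following observation.

\begin{lm}\label{liouville}
Let $\gamma$ be an algebraic integer of degree at most $D$ and house at most $H$, where $H\ge1$. If $\gamma\equiv0$ and $\ell>H^D$, then $\gamma=0$.
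\end{lm}

\begin{proof}
The norm of $\gamma$ is a multiple of $\ell$ of absolute value at most $H^D$.
\end{proof}

\section{Associated Characters of $H^r$: Local Properties}\label{sec:local}

In this section $E$ is a finite extension of $\Q_p$ with residue field $\F_q$ and inertia group $I_E$, and $X$ is a variety over $E$ of complexity at most $b$. All constants depend only on $b$, and not on $E$, $p$ or $\ell$.

A variety of the kind (i) spans a linear space of dimension less than $2b$. Moreover, the varieties of this kind have only finitely many Hilbert polynomials. They are therefore all fibres of a single smooth projective morphism
\begin{equation}\label{family}
f\colon\mathcal X\to S,
\end{equation}
where $S$ is a scheme of finite type over $\Q$, open in a Hilbert scheme. In particular, their Betti numbers are bounded.

\subsection{Bounded Monodromy}

Write $D^i_\ell(X)$ for the Weil--Deligne representation attached to $H^i(X_{\bar E},\Q_\ell)$. For $\ell=p$ it is defined by Fontaine's functor $D_{\rm pst}$, and the cohomology is semistable over a finite extension $L/E$ exactly when $I_L$ acts trivially on $D^i_p(X)$. We use two known results.

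\begin{cthm}[de Jong, Rapoport--Zink, Deligne; see \cite{Saito}]\label{weil}
If $\ell\neq p$, every eigenvalue of a lift of geometric Frobenius on $H^i(X_{\bar E},\Q_\ell)$ is a $q$-Weil integer of some integer weight between $0$ and $2i$.
\end{cthm}

\begin{cthm}[Ochiai {\cite[Theorems B and D]{Ochiai}}]\label{ochiai}
Let $g\in G_E$ induce a nonnegative integer power of geometric Frobenius on $\Fbar_q$. Then for every $\ell$, including $\ell=p$,
\[\sum_i(-1)^i\Tr\big(g\mid D^i_\ell(X)\big)\in\Z.\]
\end{cthm}

The individual terms of this sum are not known to be rational. The following weaker statement is enough for most of our argument.

\begin{prop}\label{bounded}
There are an even integer $c=c(b)>0$ and a constant $B=B(b)$ such that, for all $i$:
\begin{enumerate}
\item[(a)] for every $\ell$ and every $g\in I_E$, the element $g^c$ acts trivially on $D^i_\ell(X)$;
\item[(b)] for $\ell\neq p$, every eigenvalue of a Frobenius lift on $H^i(X_{\bar E},\Q_\ell)$ has degree at most $B$ over $\Q$.
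\end{enumerate}
If $X$ is of the kind (ii), the characteristic polynomials in (b) are rational.
\end{prop}

\begin{proof}
Let $m=\dim X$. We first show that it is enough to treat the degrees $i\neq m$. Suppose that (a) and (b) hold in these degrees, with constants $c'$ and $B'$.

For $g\in I_E$, Theorem~\ref{ochiai} shows that all powers of $g^{c'}$ have integer traces on $D^m_\ell(X)$. So $g^{c'}$ acts there with finite order, and with a rational characteristic polynomial of bounded degree. Its order is therefore bounded, which gives (a).

Next let $g$ be a lift of geometric Frobenius, and put $P_i(T)=\det(1-Tg\mid H^i)$. Applying Theorem~\ref{ochiai} to the powers of $g$ gives
\[\prod_iP_i(T)^{(-1)^i}\in\Q(T).\]
Hence the coefficients of $P_m$ lie in the field generated by the coefficients of the other $P_i$. That field has bounded degree, which gives (b). If the other $P_i$ are rational, then so is $P_m$.

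Suppose that $X$ is of the kind (i). We use induction on $m$. If $m\le1$, the degrees $i\neq m$ are immediate. If $m\ge2$, a smooth hyperplane section $Y$ over $E$ is again of the kind (i). By the weak Lefschetz theorem, $H^i(X)$ injects into $H^i(Y)$ for $i<m$, and Poincar\'e duality handles $i>m$.

Suppose that $X$ is of the kind (ii). Then $H^1(X)$ is the $H^1$ of an abelian variety of bounded dimension, which has semistable reduction once its $15$-torsion is rational. This gives (a) for $i=1$, by \cite{SGA7} for $\ell\neq p$ and by \cite{CI} for $\ell=p$. The polynomial $P_1$ is rational by \cite[Th\'eor\`eme 4.3]{SGA7}. Exterior powers now settle the case of abelian varieties, and duality gives all degrees $i\ne m$ for curves and surfaces. For a threefold with $H^2(X,\OO_X)=0$, we also have $H^2(X_{\bar E},\Q_\ell(1))=\mathrm{NS}(X_{\bar E})\otimes\Q_\ell$. Here $G_E$ acts through a finite subgroup of $\GL_{b_2}(\Z)$, which has bounded order and rational traces. Duality again gives all degrees $i\ne m$.
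\end{proof}

\subsection{Frobenius Elements at Large Primes}

When $p$ is large, the representation is tame, and we can compare it with one in characteristic $p$. Comparisons of this kind through tame fundamental groups are classical; what matters here is the uniformity in $X$.

\begin{prop}\label{rational}
There is an integer $M=M(b)>0$ such that, if $p\nmid M$ and $\ell\neq p$, then every Frobenius lift has a rational characteristic polynomial on $H^r(X_{\bar E},\Q_\ell)$.
\end{prop}

\begin{proof}
By Proposition~\ref{bounded} we may assume that $X$ is the fibre of \eqref{family} at a point $s\in S(E)$. Stratify $S$ into finitely many smooth quasi-projective subschemes, and treat each one separately. By resolution of singularities and spreading out, we may then assume the following, for a suitable $M$. The morphism $f$ is smooth and projective over a $\Z[1/M]$-scheme $S$, and $S$ is the complement of a relative strict normal crossings divisor in a smooth projective $\Z[1/M]$-scheme $\bar S$.

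The point $s$ extends to $\bar S(\OO_E)$; let $x\in\bar S(\F_q)$ be its reduction. Put $W=W(\F_q)$. The completed local ring of $\bar S_W$ at $x$ is $R=W[[t_1,\dots,t_h]]$, with coordinates in which the boundary is $t_1\cdots t_k=0$. The generic points of the boundary have characteristic zero. By Abhyankar's lemma \cite[XIII, \S5]{SGA1}, the lisse sheaf $R^rf_*\Q_\ell$ on $\operatorname{Spec}R[1/t_1\cdots t_k]$ is therefore given by a representation of
\[\Pi=\Big(\prod_{p'\neq p}\Z_{p'}(1)\Big)^{k}\rtimes\Gal(\Fbar_q/\F_q).\]
This is the Galois group of the cover obtained by extending the residue field to $\Fbar_q$ and adjoining all roots of $t_1,\dots,t_k$ of order prime to $p$.

Let $\pi$ be a uniformizer of $E$, and write $t_i(s)=u_i\pi^{a_i}$ for $i\le k$, with $u_i\in\OO_E^\times$ and $a_i>0$. Define a point $s'$ of $S$ over $E'=\F_q((T))$ by the homomorphism $R\to\F_q[[T]]$ that sends $t_i$ to $\bar u_iT^{a_i}$ for $i\le k$, and to $0$ for $i>k$.

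Choosing compatible roots of $\pi$ and of $T$ identifies the tame Galois groups of $E$ and $E'$. The homomorphism from this common group to $\Pi$ defined by $s$ is determined by the action on $\Fbar_q$ and on the prime-to-$p$ roots of the $t_i(s)$. The same holds for $s'$. By Hensel's lemma, the prime-to-$p$ roots of $u_i$ correspond equivariantly to those of $\bar u_i$. So the two homomorphisms agree up to conjugation, and
\[H^r(X_{\bar E},\Q_\ell)\simeq H^r(\mathcal X_{\bar s'},\Q_\ell)\]
as representations of the tame Galois group.

For a smooth projective variety over a local field of characteristic $p$, each element of the Weil group has rational trace on each cohomology group. This is due to Deligne and Terasoma; see \cite[Theorem 1.4]{LZ}. Apply it to the powers of the Frobenius lift.
\end{proof}

\subsection{Inertia Groups at $\ell$}

Now let $p=\ell$. For a finite extension $L/\Q_\ell$, let $\omega_{L,h}\colon I_L\to\Fbar_\ell^\times$ be the fundamental character of level $h$.

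\begin{cthm}[Caruso--Savitt {\cite[Th\'eor\`eme 1]{CS}}]\label{caruso}
Let $L/\Q_\ell$ have ramification index $\epsilon$, where $\epsilon r<\ell-1$. Let $T$ be a stable lattice in a semistable representation of $G_L$ with Hodge--Tate weights in $[0,r]$. Then each character of $I_L$ occurring in $T\otimes\Fbar_\ell$ has the form $\prod_{i=0}^{h-1}\omega_{L,h}^{n_i\ell^i}$, where $h$ is its level and $0\le n_i\le\epsilon r$.
\end{cthm}

Suppose that $\ell>c$, and let $\pi$ be a uniformizer of $E$. By Proposition~\ref{bounded}(a), the group $I_E$ acts on $D^r_\ell(X)$ through a tame quotient, which is cyclic of order dividing $c$. Hence
\begin{equation}\label{ss}
V_\ell\text{ is semistable over }L=E(\pi^{1/c}).
\end{equation}

\begin{lm}\label{inertia}
Suppose that $E/\Q_\ell$ is unramified and that $\ell>c(dr+1)+1$. Let $\psi$ be the determinant of a $d$-dimensional $G_E$-subquotient of $\Vbar_\ell$. Then there are integers $0\le m_\sigma\le cdr$, indexed by the embeddings $\sigma\colon\F_q\hookrightarrow\Fbar_\ell$, such that
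\[\psi^c(\mathrm{Art}(u))=\prod_\sigma\sigma(\bar u)^{-m_\sigma}\qquad(u\in\OO_E^\times).\]
\end{lm}

\begin{proof}
Write $q=\ell^f$, and take $L$ as in \eqref{ss}. The restriction of $\psi$ to $I_L$ is a product of $d$ characters as in Theorem~\ref{caruso}. Writing them at a common level $h$ divisible by $f$, we get
\[\psi|_{I_L}=\prod_{i\in\Z/h}\omega_{L,h}^{m_i\ell^i},\qquad 0\le m_i\le cdr<\ell-1.\]
The $m_i$ are unique, being digits in base $\ell$. Since $\psi$ is a character of $G_L$, its restriction to $I_L$ equals its own $q$th power. So $m_{i+f}=m_i$, and $\psi|_{I_L}=\prod_{i\in\Z/f}\omega_{L,f}^{m_i\ell^i}$.

For $g\in I_E$ we have $g^c\in I_L$ and $\omega_{L,f}(g^c)=\omega_{E,f}(g)$. Thus $\psi^c|_{I_E}=\prod_{i\in\Z/f}\omega_{E,f}^{m_i\ell^i}$. By local class field theory, the characters $\omega_{E,f}^{\ell^i}$ correspond to the characters $u\mapsto\sigma(\bar u)^{-1}$; see \cite[\S1.5]{Serre72}.
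\end{proof}

\section{Associated Characters of $H^r$: Global Analysis}\label{sec:global}

We return to a variety $X$ over $K$, and fix an associated character $\psi$ of degree $d$. Note that $r$ and $d$ are bounded. We assume throughout that $\ell\nmid\Delta_K$ and $\ell>c(dr+1)+1$.

\subsection{The Type of $\psi$}

For each prime $v\nmid\ell$ of $K$, choose a Frobenius element $\Frob_v\in G_K$. Choose also a product $\alpha_v$ of $d$ of its $b_r$ eigenvalues on $V_\ell$, such that
\[\psi(\Frob_v)\equiv\alpha_v.\]

\begin{lm}\label{alpha}
The number $\alpha_v$ is an $\Nm v$-Weil integer of weight at most $2dr$, and has bounded degree. If $v\nmid M$, its degree is at most $\binom{b_r}{d}$.
\end{lm}

\begin{proof}
The first assertion follows from Theorem~\ref{weil} and Proposition~\ref{bounded}(b). If $v\nmid M$, then by Proposition~\ref{rational} every conjugate of $\alpha_v$ is again a product of $d$ of the $b_r$ eigenvalues.
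\end{proof}

By Proposition~\ref{bounded}(a), the $c$th power of any element of an inertia group at $v\nmid\ell$ is unipotent on $V_\ell$. So $\psi^c$ is unramified away from $\ell$. It is also trivial at the real places, because $c$ is even. We regard it as a character of the group of ideals prime to $\ell$.

\begin{lm}\label{type}
There is a type $\mu$ with values in $\frac1c\Z\cap[0,dr]$ such that
\[\psi^c((x))\equiv x^{c\mu}\qquad\text{for all $x\in K^\times$ prime to $\ell$.}\]
\end{lm}

\begin{proof}
Since $\ell$ is unramified in $K$, reduction modulo $\fl$ identifies $\Sigma_K$ with the set of pairs consisting of a prime $v\mid\ell$ and an embedding of its residue field into $\Fbar_\ell$. Put $\mu(\sigma)=m_\sigma/c$, with $m_\sigma$ as in Lemma~\ref{inertia}, and apply Artin reciprocity to $x$.
\end{proof}

We fix this type $\mu$. It is not yet known to be balanced.

\subsection{Short Relations}

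To turn the congruence of Lemma~\ref{type} into an equality, we need $x$ to be small. We also need it to have few prime factors, since each new factor $\alpha_v$ can multiply the degree of the product.

\begin{lm}\label{sieve}
Let $\xi\in\OO_K$, let $Q$ be a positive integer, and let $H$ be an upper bound for $Q$ and for the house of $\xi$. Then there is a nonzero $x\in\xi+Q\Z$ of house at most $CH^2$ which is divisible by at most $C$ distinct prime ideals not dividing $Q$.
\end{lm}

\begin{proof}
The polynomial $\phi(T)=\Nm_{K/\Q}(\xi+QT)$ has degree at most $n$, and its leading coefficient is a power of $Q$. So it has at most $n$ roots modulo any prime not dividing $Q$.

Sift the integers $1\le t\le Y$ by removing the roots of $\phi$ modulo each prime $p'\nmid Q$ with $n<p'\le Y^{1/u}$. This is a sieve of dimension at most $n$, and the remainder for a squarefree modulus with $j$ prime factors is at most $n^j$. By the fundamental lemma \cite[Theorem 2.5]{HR}, there are $u$ and $Y_0\ge2$, depending only on $n$, such that at least two integers survive when $Y\ge Y_0$.

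Take $Y=\max(Y_0,H)$, and choose a surviving $t$ with $x=\xi+Qt\neq0$. The house of $x$ is at most $2Y^2$, so $|\phi(t)|\le Y^{3n}$. Hence $\phi(t)$ has at most $3nu$ prime factors greater than $Y^{1/u}$. Its other prime factors divide $Q$ or are at most $n$.
\end{proof}

The next proposition is the key step. It says that the tame inertia weights of $\psi$ at $\ell$ are the slopes of Frobenius at any small prime of degree one.

Let $v$ be a prime of $K$ whose norm is a prime number $p\nmid\Delta_K$. For a prime $\fP$ of $\Qbar$ above $p$, normalize $\ord_\fP(p)=1$. Since $K_v=\Q_p$, exactly one embedding $\sigma_\fP\in\Sigma_K$ pulls $\fP$ back to $v$. We have $\sigma_{\tau\fP}=\tau\sigma_\fP$ for $\tau\in G_\Q$, so every embedding is of the form $\sigma_\fP$.

\begin{prop}\label{slopes}
If $\ell>C(p\Delta_K)^C$, then
\[\ord_\fP(\alpha_v)=\mu(\sigma_\fP)\qquad\text{for every }\fP\mid p.\]
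In particular, $\mu$ is balanced, its weight is the weight of $\alpha_v$, and $F_\mu\subset\Q(\alpha_v)$.
\end{prop}

\begin{proof}
By Minkowski's theorem, $\OO_K$ has a $\Z$-basis whose elements have house at most $C\Delta_K^{1/2}$. By the Chinese remainder theorem modulo $p^2$, there is therefore a $\xi\in\OO_K$ of house at most $Cp^2\Delta_K^{1/2}$ that is a uniformizer at $v$ and a unit at the other primes above $p$. Apply Lemma~\ref{sieve} with $Q=p^2$. We obtain $x\in\OO_K$ of house at most $C(p\Delta_K)^C$ with
\[(x)=v\cdot v_1^{k_1}\cdots v_s^{k_s},\]
where $s$ is bounded and no $v_i$ divides $p$. As $|\Nm(x)|<\ell$, the element $x$ is prime to $\ell$. Lemma~\ref{type} gives
\begin{equation}\label{relation}
\big(\alpha_v\alpha_{v_1}^{k_1}\cdots\alpha_{v_s}^{k_s}\big)^c\equiv x^{c\mu}.
\end{equation}
By Lemma~\ref{alpha}, the left side is an algebraic integer of bounded degree and of house at most $|\Nm(x)|^{cdr}$. The right side is an algebraic integer of degree at most $n!$ and of house at most $C(p\Delta_K)^C$. By Lemma~\ref{liouville}, the two sides of \eqref{relation} are equal.

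Each $\alpha_{v_i}$ divides a power of $\Nm v_i$, and so is a unit at $\fP$. Also, $\ord_\fP(\sigma x)$ is $1$ for $\sigma=\sigma_\fP$ and $0$ otherwise. Taking $\ord_\fP$ in \eqref{relation} gives the formula.

Let $a$ be the weight of $\alpha_v$. For any complex conjugation $\iota$ we have $\alpha_v\cdot\iota\alpha_v=p^a$, so $\mu(\sigma_\fP)+\mu(\iota\sigma_\fP)=a$. Finally, if $\tau\in G_\Q$ fixes $\alpha_v$, then $\ord_{\tau\fP}(\alpha_v)=\ord_\fP(\alpha_v)$ for every $\fP$, so $\tau$ fixes $\mu$.
\end{proof}

\subsection{Proof of the Main Theorem}

We need small primes in each ideal class.

\begin{cthm}[Weiss \cite{Weiss}; Thorner--Zaman {\cite[Theorem 3.1]{TZ}}]
There is a constant $C_1=C_1(n)$ such that, for $y\ge C_1\Delta_K^{C_1}$, every ideal class of $K$ contains at least $y^{1/2}$ primes of degree one and norm at most $y$.
\end{cthm}

At most $C\log(2\Delta_K)$ primes of $K$ divide $M\Delta_K$. So we can choose in each ideal class a prime whose norm is a prime number $p\le C\Delta_K^C$ with $p\nmid M\Delta_K$. We call these the \emph{test primes}.

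\begin{thm}\label{main}
There are positive integers $C$ and $w$, depending only on $b$ and $n$, with the following property. Let $[K:\Q]\le n$, let $X/K$ have complexity at most $b$, and let $\ell>C\Delta_K^C$. For every associated character $\psi$ of degree $d$, there is a balanced type $\mu$ with values in $[0,dr]$ such that
\[\psi^{e(\mu)w}\equiv\chi_\mu^w\qquad\text{and}\qquad e(\mu)\cdot[F_\mu:\Q]\le\binom{b_r}{d}.\]
\end{thm}

\begin{proof}
Take $C$ so large that Proposition~\ref{slopes} applies to all the test primes. Then the type $\mu$ of Lemma~\ref{type} is balanced, say of weight $a$. Put $F=F_\mu$ and $e=e(\mu)=e_0e_1$, as in Section~\ref{sec:alg}.

We first prove the inequality. Choose a test prime $v$, of norm $p$, whose image under \eqref{clw} has order $e_1$. Put
\[j=[\Q(\alpha_v):F],\qquad\beta=\Nm_{\Q(\alpha_v)/F}(\alpha_v).\]
Since $G_F$ fixes $\mu$, Proposition~\ref{slopes} shows that all conjugates of $\alpha_v$ over $F$ have the same valuations. Hence $\ord_\fP(\beta)=j\mu(\sigma_\fP)$ for $\fP\mid p$. These numbers are integers, because $p$ is unramified in $F$. So $e_0\mid j$, and
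\[(\beta)=(v^{e_0\mu})^{j/e_0},\qquad\beta\bar\beta=p^{aj}.\]
This shows that $e_1$ divides $j/e_0$. Therefore $e\cdot[F:\Q]\le[\Q(\alpha_v):\Q]$, which is at most $\binom{b_r}{d}$ by Lemma~\ref{alpha}.

Now let $w$ be a bounded multiple of $c$ that kills every root of unity of degree at most $2^{b_r}$. Consider the character
\[\eta=\psi^{ew}\cdot(\chi_\mu^{w}\bmod\fl)^{-1}\]
of the group of ideals prime to $\ell$. By Lemma~\ref{type} and \eqref{principal}, it is trivial on principal ideals. It remains to show that $\eta(v)=1$ for each test prime $v$.

By Proposition~\ref{slopes}, the numbers $\alpha_v^e$ and $\chi_\mu(v)$ lie in $\Q(\alpha_v)$ and have the same valuation at every finite place. All their conjugates have absolute value $(\Nm v)^{ae/2}$. Their ratio is therefore a root of unity in $\Q(\alpha_v)$, and is killed by $w$. So $\psi^{ew}(v)\equiv\alpha_v^{ew}=\chi_\mu^w(v)$.
\end{proof}

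\subsection{Some Corollaries}

\begin{cor}\label{nocm}
In Theorem~\ref{main}, suppose that $K$ has no CM subfield. Then $\psi^{2w}=\cyc_\ell^{aw}$ for an integer $0\le a\le2dr$.
\end{cor}

\begin{proof}
By Lemma~\ref{cmfield}, $\mu$ is the constant $a/2$ and $F_\mu=\Q$. So $e(\mu)$ is $1$ or $2$, and $\chi_\mu(\fa)=\pm(\Nm\fa)^{ae(\mu)/2}$.
\end{proof}

\begin{cor}
Suppose that $K$ has no CM subfield and that $r$ is odd. Let $v$ be a prime of good reduction for $X$ at which the Newton slopes of $H^r$ are integers, such as a prime of ordinary reduction. If $\ell>C(\Delta_K\Nm v)^C$, then every irreducible constituent of $\Vbar_\ell$ has even dimension.
\end{cor}

\begin{proof}
Let $\psi$ be the determinant of a constituent of dimension $d$. Corollary~\ref{nocm} and Lemma~\ref{liouville} give $\alpha_v^{2w}=(\Nm v)^{aw}$. By the Weil conjectures, $\alpha_v$ has weight $dr$, so $a=dr$. Thus $dr/2$ is a sum of Newton slopes, and $d$ is even.
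\end{proof}

\section{The Special Case of Small Conductor}\label{sec:small}

When $X$ has good reduction at enough small primes, the identities that we obtain at those primes extend to the whole Galois group. We prove this using the fixed representation $\rho\colon G_K\to\GL(V_2)$. At a prime $v\nmid2\ell$ of good reduction, Frobenius has the same characteristic polynomial on $V_2$ and on $V_\ell$, by the Weil conjectures.

\subsection{Identities Detected by Small Primes}

The following theorem was proved over $\Q$ and $\Q(\sqrt{-3})$ in \cite{OpenAI}. A zero-free half-plane over every number field is due to Cureton and Thorner \cite{CT}. We quote the version of Liu \cite{Liu}; any fixed half-plane would serve.

\begin{cthm}[\cite{Liu}]\label{qrh}
The $L$-function of a finite-order Hecke character of a number field has no zero with $\operatorname{Re}s>7/8$.
\end{cthm}

The next lemma is the usual consequence. See \cite{FSW} for effective Chebotarev theorems under the same input.

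\begin{lm}\label{cheb}
Let $L/K$ be a Galois extension of bounded degree, and let $N$ be a positive integer. Every conjugacy class of $\Gal(L/K)$ contains the Frobenius of an unramified prime $v\nmid N$ with $\Nm v\le C(\log3\Delta_LN)^{10}$.
\end{lm}

\begin{proof}
Let $g\in\Gal(L/K)$ have order $h$ and fixed field $K'$, and put $\mathcal L=\log3\Delta_LN$. Let $\phi$ be a character of the cyclic group $\Gal(L/K')$. By Theorem~\ref{qrh} and the partial fraction expansion, $(L'/L)(s,\phi)\ll\mathcal L\log(2+|s|)$ on the line $\operatorname{Re}s=8/9$. Moving the contour to this line gives, for $y\ge2$,
\[\sum_{\fa}\Lambda(\fa)\phi(\fa)e^{-\Nm\fa/y}=\delta_{\phi=1}\,y+O(y^{8/9}\mathcal L).\]
Higher prime powers, primes of degree greater than one, and primes dividing $\Delta_LN$ contribute $O(y^{1/2}\mathcal L)$. By orthogonality, the remaining primes of $K'$ with Frobenius $g$ contribute $y/h+O(y^{8/9}\mathcal L)$. For a suitable bounded $A$, those of norm greater than $Ay$ contribute at most $y/2h$. So for $y=C\mathcal L^{10}$ there is one of norm at most $Ay$. It has degree one, and the prime of $K$ below it is as required.
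\end{proof}

The following argument is Faltings's \cite{Faltings}.

\begin{lm}\label{faltings}
Let $\varrho\colon G_K\to\GL_t(\Z_2)$ be continuous and unramified outside the primes dividing $N$, with $t$ bounded. Let $P$ be a polynomial of bounded degree in the matrix entries, with coefficients in $\C_2$, such that $P\circ\varrho$ is a class function. Suppose that $P(\varrho(\Frob_v))=0$ for all $v\nmid N$ with $\Nm v\le C(\log3\Delta_KN)^{10}$. Then $P$ vanishes on the Zariski closure of $\varrho(G_K)$.
\end{lm}

\begin{proof}
Let $R$ be the $\Z_2$-algebra spanned by the image of $\bigoplus_{j\le\deg P}\varrho^{\otimes j}$. It has bounded rank, and $P$ defines a linear form on it. Let $L$ be the field cut out by $G_K\to(R/2R)^\times$. It has bounded degree and is unramified over $K$ outside $N$, so $\log\Delta_L\le C\log3\Delta_KN$. By Lemma~\ref{cheb}, the conjugates of the given Frobenius elements cover $\Gal(L/K)$. They therefore span $R/2R$, and by Nakayama's lemma they span $R$.
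\end{proof}

We will evaluate such identities on Hodge--Tate cocharacters. Given an embedding $K\hookrightarrow\C_2$, the Hodge--Tate grading of a Hodge--Tate representation defines a cocharacter over $\C_2$ of the Zariski closure of its image \cite{SerreHT}. On $V_2$, its weights are the Hodge weights of $H^r(X)$.

\subsection{Lifting Associated Characters}

\begin{thm}\label{lift}
There is a constant $C=C(b,n)$ such that, if $\ell>C(\Delta_K\log3N_X)^C$, then every associated character $\psi$ of degree $d$ is the reduction of an algebraic Hecke character $\chi$ of weight $dr$. Each exponent in the infinity type of $\chi$ is a sum of $d$ of the $b_r$ Hodge weights of $H^r(X)$. For almost all $v$, the value $\chi(v)$ is a root of unity times a product of $d$ of the Frobenius eigenvalues at $v$.
\end{thm}

\begin{proof}
Let $\mu$, $e=e(\mu)$ and $w$ be as in Theorem~\ref{main}, and put $\Xi=\chi_\mu^w$ and $N=2\ell N_X$. Let $\Xi_2\colon G_K\to(\OO_{F_\mu}\otimes\Z_2)^\times$ be the $2$-adic character of $\Xi$. Fix an embedding $j\colon\Qbar\hookrightarrow\C_2$, and consider
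\[P(g)=\det\big(\textstyle\bigwedge^d\rho(g)^{ew}-j\,\Xi_2(g)\big).\]
This is a class function, and a polynomial of bounded degree in the entries of $\varrho=\rho\oplus\Xi_2$.

Let $v\nmid N$ have norm at most $C(\log3\Delta_KN)^{10}$. The congruent algebraic integers $\alpha_v^{ew}$ and $\Xi(v)$ have bounded degree, and house at most $(\Nm v)^C$. By our hypothesis on $\ell$ and Lemma~\ref{liouville}, they are equal. So $P(\Frob_v)=0$. At least one such $v$ exists, and comparing absolute values shows that $\mu$ has weight $dr$. By Lemma~\ref{faltings}, $P$ vanishes on the Zariski closure of $\varrho(G_K)$.

Let $\sigma\in\Sigma_K$. For the embedding $j\sigma\colon K\hookrightarrow\C_2$, the character $j\,\Xi_2$ has Hodge--Tate weight $ew\mu(\sigma)$. Evaluating $P$ on the Hodge--Tate cocharacter shows that $\mu(\sigma)$ is a sum of $d$ of the Hodge weights. In particular $\mu$ takes integer values.

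Since $\mu$ is integral and balanced, it is the infinity type of an algebraic Hecke character $\chi$ \cite[Chapter II]{SerreAb}. After twisting by a character of finite order, we may assume that $\chi$ reduces to $\psi$. Then $\chi^{ew}\Xi^{-1}$ has finite order and trivial reduction, so its order is a power of $\ell$. As $\ell\nmid ew$, a further twist by a character of $\ell$-power order gives $\chi^{ew}=\Xi$, without changing the reduction. The last assertion now follows from $P(\Frob_v)=0$.
\end{proof}

\begin{cor}\label{cmcor}
There is a constant $C=C(b,n)$ such that the following hold for $\ell>C(\Delta_K\log3N_X)^C$.
\begin{enumerate}
\item If $r$ is odd and $K$ has no CM subfield, then every irreducible constituent of $\Vbar_\ell$ has even dimension.
\item If $\Vbar_\ell$ is a sum of characters, then for every prime $\ell'$ the semisimplification of $V_{\ell'}$ is potentially abelian.
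\end{enumerate}
\end{cor}

\begin{proof}
In the first case, the type of the determinant of a $d$-dimensional constituent is the constant $dr/2$, and it is an integer by Theorem~\ref{lift}.

In the second case, write $\Vbar_\ell=\bigoplus_i\psi_i$. By Theorem~\ref{main} there is a bounded $k$ such that each $\psi_i^k$ is the reduction of a Hecke character $\Xi_i$, a bounded power of some $\chi_\mu^w$. So for primes $v\nmid2\ell N_X$,
\[\det\big(T-\Frob_v^k\mid V_\ell\big)\equiv\prod_i\big(T-\Xi_i(v)\big).\]
By Lemma~\ref{liouville} this is an equality for small $v$. By Lemma~\ref{faltings}, applied to each coefficient, it is an equality for all such $v$.

Now let $\ell'$ be any prime, and let $G$ be the Zariski closure of the image of $G_K$ on the sum of $V_{\ell'}$ and the $\ell'$-adic characters of the $\Xi_i$. By the Chebotarev density theorem, the same identity holds on $G$. The characters are trivial on the derived group of $G^\circ$, so the $k$th power of each element of this connected group is unipotent. The derived group is therefore unipotent, and $G^\circ$ is solvable. The Lie--Kolchin theorem finishes the proof.
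\end{proof}

\begin{rem}
If $X$ is the fibre of a fixed family at a point $s$, then $\log N_X$ is at most linear in the logarithmic height of $s$. In that case the bound in Theorem~\ref{lift} is polynomial in $\Delta_K$ and the height.
\end{rem}

\subsection{Heavenly Varieties}

If the constituents of $\Vbar_\ell$ are already known to be powers of $\cyc_\ell$, then Section~\ref{sec:global} is not needed, and the dependence on $K$ improves.

\begin{thm}\label{rt}
There is a constant $C=C(b,n)$ such that, if $X$ is heavenly at $\ell$ in degree $r$ and $\ell>C(\log3\Delta_K)^C$, then $h^{i,r-i}(X)=0$ for all $i\neq r/2$.
\end{thm}

\begin{proof}
Write $\Vbar_\ell=\bigoplus_{i=1}^{b_r}\cyc_\ell^{k_i}$. Choose a prime of $K$ above $\ell$, possibly ramified, and take $L$ as in \eqref{ss}. The absolute ramification index $\epsilon$ of $L$ is at most $nc$. On $I_L$ we have $\cyc_\ell=\omega_{L,1}^{\epsilon}$. So Theorem~\ref{caruso} gives integers $0\le m_i\le\epsilon r$ with $\epsilon k_i\equiv m_i\pmod{\ell-1}$. Hence, for every $v\nmid\ell$,
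\[\det\big(T-\Frob_v^{\epsilon}\mid V_\ell\big)\equiv\prod_i\big(T-(\Nm v)^{m_i}\big).\]
Both sides have integer coefficients of absolute value at most $C(\Nm v)^C$. By our hypothesis on $\ell$, they are equal for all $v\nmid2\ell$ with $\Nm v\le C(\log6\ell\Delta_K)^{10}$. Comparing the absolute values of the roots at one such prime gives $m_i=\epsilon r/2$ for all $i$.

Let $\kappa$ be the $2$-adic cyclotomic character. Apply Lemma~\ref{faltings} to $\rho\oplus\kappa$ with $N=2\ell$. It shows that
\[\det\big(T-\rho(g)^{\epsilon}\big)=\big(T-\kappa(g)^{\epsilon r/2}\big)^{b_r}\]
on the Zariski closure of the image. Evaluating on a Hodge--Tate cocharacter, we find that every Hodge weight of $H^r(X)$ equals $r/2$.
\end{proof}

\end{document}
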